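\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hup}{\overline{h}}
\newcommand{\hlo}{\underline{h}}
\DeclareMathOperator{\dv}{div}

\title{Embedded Stable Minimal Hypersurfaces of Infinite Topological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
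We show that finite Morse index does not force a complete embedded minimal hypersurface of Euclidean space to have finite topology. For every sufficiently large $n$ we construct a complete, embedded, two-sided, stable minimal hypersurface in $\R^{n+1}$ with bounded second fundamental form and infinite first Betti number. It spirals onto an area-minimizing hypersurface. We also construct a properly immersed stable example of infinite first Betti number, whose area in a ball of large radius $R$ is comparable to $R^n\log R$.

Both examples are radial graphs over an infinite cyclic cover of a Hardt--Simon leaf. They are trapped between barriers which join two spirals of different pitch, and which are modelled on a viscous shock.
\end{abstract}

\bigskip

Let $M$ be a complete, connected, two-sided minimal hypersurface of $\R^{n+1}$, with second fundamental form $A$. Its Morse index is the largest dimension of a space of compactly supported functions on which
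\[
Q(f)=\int_M|\nabla f|^2-|A|^2f^2
\]
is negative definite, and $M$ is stable if the index is zero. We say that $M$ has finite topological type if it is homeomorphic to the interior of a compact manifold with boundary. This paper concerns the following question: \emph{if $M$ has finite index, must it have finite topological type?}

\bigskip

For $n=2$ the answer is yes, by Fischer-Colbrie \cite{FC} and Gulliver \cite{Gu}, who showed that finite index is equivalent to finite total curvature. Tysk \cite{Ty} extended this equivalence to $3\le n\le 6$ under Euclidean volume growth. For $n\le5$ the growth assumption was removed through the work of Chodosh--Li \cite{CL}, Chodosh--Li--Minter--Stryker \cite{CLMS} and Mazet \cite{Ma} (see \cite[Appendix A]{CG}). For $n=6$, Hong--Li--Wang \cite{HLW} recently proved that a stable $M$ is a hyperplane. When $n\geq 7$ there are non-flat stable examples, and finite index no longer gives finite total curvature. Nevertheless, for $n=7$ Edelen \cite{Ed} obtained diffeomorphism finiteness theorems under bounds on index and area.

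\bigskip

Part of the topology is controlled in every dimension $n\ge3$. Cao--Shen--Zhu \cite{CSZ} proved that a stable $M$ has one end. Li--Wang \cite{LW} proved that if the index is finite, then the space of $L^2$ harmonic $1$-forms is finite dimensional and $M$ has finitely many ends. These results leave open whether the first Betti number $b_1(M)$ is finite. We show that it need not be, even if $M$ is stable and embedded. The general statement is Theorem \ref{thm:main}, at the end of this introduction, and we begin with its main consequence.

\begin{cor}\label{cor:main}
There is an $n_0$ such that, for every $n\ge n_0$, the following exist in $\R^{n+1}$:
\begin{enumerate}
\item a complete, connected, embedded, two-sided, stable minimal hypersurface $M_1$, with bounded second fundamental form and $b_1(M_1)=\infty$;
\item a complete, connected, properly immersed, two-sided, stable minimal hypersurface $M_2$, with bounded second fundamental form and $b_1(M_2)=\infty$, whose area in $B_R(0)$ is comparable to $R^n\log R$ for large $R$.
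\end{enumerate}
In particular, neither hypersurface has finite topological type.
\end{cor}

Without the index condition such behaviour is common. For instance, Aryan--McWeeney \cite{AM} construct complete, embedded, non-proper minimal hypersurfaces by adding infinitely many catenoidal necks. Each such neck is unstable, so this method cannot be used here.

\bigskip

The topology in our examples comes instead from a covering space. Zhang \cite{Zh}, using the doubling construction of Kapouleas--McGrath \cite{KM}, recently found area-minimizing cones whose links are products of a sphere and a surface of high genus. By Hardt--Simon \cite{HS}, each side of such a cone is foliated by dilations of a smooth minimizing hypersurface $S$. For a suitable side, $S$ has an infinite cyclic cover $\tilde S$ with $b_1(\tilde S)=\infty$. The covering map $\tilde S\to S\subset\R^{n+1}$ is already a stable minimal immersion, but it merely traverses $S$ infinitely often, and is neither injective nor proper. Our task is to pull its sheets apart.

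\bigskip

We outline how this is done. A function $h$ on $\tilde S$ defines a radial graph $y\mapsto e^{h(y)}y$, and every minimal radial graph is stable. The implicit function theorem gives solutions $u_\eps$ which increase by a small constant $\eps$ from each sheet to the next. For $\eps\neq0$ these spiral into the origin and are incomplete. We therefore look for a solution which resembles $u_\eps$ at one end of the cover, and $u_0=0$ or $u_{-\eps}$ at the other. Far out on $S$, and after averaging over the link, the equation is approximately of Burgers type. The Hopf--Cole transformation \cite{Ho,Co} then suggests the profile $k^{-1}\log(e^{ku_\eps}+e^{ku_{\eps'}})$. After a small correction, this profile is a supersolution when $k$ is below an explicit value and a subsolution when $k$ is above it (Section \ref{sec:barriers}). We solve between these barriers in Section \ref{sec:solve}. The argument needs $S$ to approach the cone at the slower of the two possible rates, and Section \ref{sec:slow} derives this from a curvature bound.

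\bigskip

The terminology in the following statement is recalled in Section \ref{sec:cones}.

\begin{thm}\label{thm:main}
Let $\mathbf C\subset\R^{n+1}$ be a regular, strictly stable, area-minimizing hypercone, and let $S$ be a Hardt--Simon leaf of $\mathbf C$ with slow decay. Let $\tilde S\to S$ be a connected infinite cyclic cover. Then there are complete, two-sided, stable minimal immersions $X_1,X_2\colon\tilde S\to\R^{n+1}$, each satisfying $\inf|X_i|>0$ and $|A|\le C|X_i|^{-1}$, such that:
\begin{enumerate}
\item $X_1$ is an embedding. Its image is a closed subset of the open set $\bigcup_{s>1}sS$, and its closure in $\R^{n+1}$ is $X_1(\tilde S)\cup S$.
\item $X_2$ is proper, and for all large $R$,
\[
C^{-1}R^n\log R\le \mathrm{Area}\,\big(X_2^{-1}(B_R(0))\big)\le CR^n\log R .
\]
\end{enumerate}
\end{thm}

We point out what is not proved here. The hypersurface $M_1$ is not proper in $\R^{n+1}$, and we do not obtain an example which is both proper and embedded. Neither example has Euclidean volume growth, so the question remains open under that additional hypothesis. The dimension $n_0$ depends on constants in \cite{Zh}, and is not explicit.

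\tableofcontents

\section{Preliminaries}

We fix a H\"older exponent $\alpha\in(0,1)$. H\"older norms on non-compact manifolds are suprema of the norms over unit balls. Standard results on linear elliptic equations are taken from \cite{GT}.

\subsection{Minimizing Cones and Their Leaves}\label{sec:cones}

A regular minimal hypercone $\mathbf C\subset\R^{n+1}$ is the cone over a smooth, closed, connected, embedded minimal hypersurface $L\subset\Sph^n$. Let $\mu\ge0$ be the largest eigenvalue of $\Delta_L+|A_L|^2$, with eigenfunction $\varphi>0$. The cone is \emph{strictly stable} if $\mu<(n-2)^2/4$. In that case $r^{\gamma_\pm}\varphi$ are Jacobi fields on $\mathbf C$, where
\[
\gamma_\pm=-\frac{n-2}{2}\pm\sqrt{\frac{(n-2)^2}{4}-\mu},\qquad \gamma_-<1-\frac n2<\gamma_+\le0 .
\]

\begin{proposition}[Hardt--Simon {\cite[Sections 1--3]{HS}}]\label{prop:HS}
Let $\mathbf C$ be regular, area-minimizing and strictly stable, and let $\Omega$ be a component of $\Sph^n\setminus L$. The open cone over $\Omega$ contains a smooth, properly embedded, area-minimizing hypersurface $S$, at distance $1$ from the origin, which meets each ray of this open cone exactly once and transversally. Outside a compact set, $S$ is the normal graph over the end of $\mathbf C$ of a function
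\begin{equation}\label{eq:expansion}
v=c\,r^{\gamma}\varphi+O(r^{\gamma-\delta}),
\end{equation}
where $c,\delta>0$ and $\gamma\in\{\gamma_+,\gamma_-\}$.
\end{proposition}

By Schauder estimates, \eqref{eq:expansion} may be differentiated any number of times, after decreasing $\delta$ if necessary. Radial projection is a diffeomorphism from $S$ onto $\Omega$.

\begin{definition}
We call $S$ the \emph{Hardt--Simon leaf} over $\Omega$. It has \emph{slow decay} if $\gamma=\gamma_+$.
\end{definition}

Until the end of Section \ref{sec:proof} we work under the hypotheses of Theorem \ref{thm:main}, and we set
\[
\gamma=\gamma_+,\qquad \kappa=n-2+2\gamma>0 .
\]
Let $g$ be the induced metric on $S$, and $y$ the position vector. Choose the unit normal $\nu$ so that $\psi=\langle y,\nu\rangle>0$, and let $V=y-\psi\nu$ be the tangential part of $y$. We define
\[
\bar g=|y|^{-2}g,\qquad b=\psi/|y|,\qquad w=|y|^{n-2}\psi^2 .
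\]
Using $t=\log r$, we identify the end of $S$ with $[T_0,\infty)\times L$. We extend $t$ to a smooth function $t\ge0$ on $S$ which is less than $T_0$ off the end. On the end,
\[
\psi=(v-r\partial_rv)\big(1+O(r^{2\gamma-2})\big)=c(1-\gamma)r^\gamma\varphi\,\big(1+O(r^{-\delta})\big).
\]
Hence we can fix $\delta\in(0,\kappa)$ such that, up to errors which are $O(e^{-\delta t})$ with all derivatives,
\begin{equation}\label{eq:asymp}
\begin{gathered}
\bar g= dt^2+g_L,\qquad V=\partial_t,\qquad b=0,\\
d\log w=\kappa\,dt+2\,d\log\varphi,\qquad d\log b=(\gamma-1)\,dt+d\log\varphi .
\end{gathered}
\end{equation}
In particular $\bar g$ is complete and has bounded geometry. Note also that $|V|_{\bar g}\le1$. We take $T_0$ so large that $|\partial_t|_{\bar g}\le2$ and $|\partial_t\log|y|-1|\le1/4$ on the end.

\bigskip

Let $\pi\colon\tilde S\to S$ be the cover, and let $\tau$ generate its deck group. We lift all of the objects above to $\tilde S$ without changing notation. The cover is given by a non-zero class in $H^1(S;\mathbb Z)$, which we represent by a closed $1$-form whose restriction to the end is pulled back from a closed form $\eta_0$ on $L$. Integrating gives a function $\theta_0$ on $\tilde S$ with
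\[
\theta_0\circ\tau=\theta_0+1,\qquad \partial_t\theta_0=0\ \text{ over the end}.
\]
Since $H^1(\Sph^n;\R)=0$, the Mayer--Vietoris sequence shows that $H^1(\overline\Omega;\R)\to H^1(L;\R)$ is injective. Thus $\eta_0$ is not exact.

\subsection{Radial Graphs and Stability}\label{sec:radial}

For a function $h$ on $\tilde S$ define $X_h=e^hy\colon\tilde S\to\R^{n+1}$, and put
\[
a=1+Vh,\qquad J=\big(a^2+\psi^2|\nabla^gh|_g^2\big)^{1/2}>0 .
\]
We have
\begin{equation}\label{eq:dX}
dX_h(\xi)=e^h\big(\xi+dh(\xi)\,y\big).
\end{equation}
It follows that $X_h$ is an immersion, with area element $e^{nh}J\,d\mu_g$ and unit normal $\nu_h=(a\nu-\psi\nabla^gh)/J$. In particular
\[
\langle X_h,\nu_h\rangle=e^h\psi/J>0 .
\]
If $X_h$ is minimal, this function is the Jacobi field generated by dilations. As it is positive, \emph{every minimal $X_h$ is two-sided and stable} \cite{FS}.

\bigskip

The derivative of $J$ with respect to $\nabla^gh$ is $(aV+\psi^2\nabla^gh)/J$, and $\dv_gV=n$ because $S$ is minimal. The first variation of area in the direction of a compactly supported function $f$ is therefore $-\int e^{nh}f\,\mathcal E(h)\,d\mu_g$, where
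\[
\mathcal E(h)=\dv_g\Big(\frac{aV+\psi^2\nabla^gh}{J}\Big)-\frac{na}{J}
=\dv_g\Big(\frac{\psi^2\nabla^gh}{J}\Big)+V\Big(\frac aJ\Big).
\]
From now until the end of Section \ref{sec:proof}, $\nabla$, $\dv$ and norms of tensors on $S$ refer to $\bar g$. Then $J^2=a^2+b^2|\nabla h|^2$, and $a/J=1-b^2|\nabla h|^2/(J(J+a))$ when $|\nabla h|\le1/2$. Dividing $\mathcal E$ by $b^2$, we see that for such $h$ the immersion $X_h$ is minimal if and only if
\begin{equation}\label{eq:N}
\cN(h):=\frac1w\dv\Big(\frac{w\nabla h}{J}\Big)-\frac1{b^2}\,V\Big(\frac{b^2|\nabla h|^2}{J(J+a)}\Big)=0 .
\end{equation}

Write $z(h)=(\nabla h,\nabla^2h)$. Then $\cN(h)=\mathbf N(y,z(h))$, where $\mathbf N$ is smooth for $|z|\le1/2$ and $\mathbf N(y,0)=0$. There is no dependence on the value of $h$. The functions $w$ and $b$ enter $\mathbf N$ only through $d\log w$, $d\log b$ and $b^2$. So by \eqref{eq:asymp}, $\mathbf N$ and all of its derivatives are bounded, and converge at rate $e^{-\delta t}$ to limits independent of $t$. The linear and quadratic Taylor terms of $\mathbf N$ at $z=0$ are
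\begin{equation}\label{eq:Lq}
\cL h=\frac1w\dv(w\nabla h),\qquad
q(h)=-\frac1w\dv\big(w\,(Vh)\nabla h\big)-\frac1{2b^2}V\big(b^2|\nabla h|^2\big).
\end{equation}
If $dh$ is $\tau$-invariant, then $\cN(h)$, $\cL h$ and $q(h)$ descend to $S$.

\subsection{Weighted Spaces}

Fix a cutoff function $\phi(t)$ which is supported in the end and equals $1$ for large $t$. Let $\cF$ be the Banach space of functions on $S$ of the form
\[
f=\phi f_\infty+f_0,\qquad f_\infty\in C^{0,\alpha}(L),\quad e^{\delta t}f_0\in C^{0,\alpha}(S).
\]
We call $f_\infty$ the limit of $f$, and we set $\langle f\rangle=\int_Lf_\infty\varphi^2\big/\int_L\varphi^2$. Let $\cU$ be the Banach space of functions of the form
\[
u=\beta t+\phi u_\infty+u_0,\qquad \beta\in\R,\quad u_\infty\in C^{2,\alpha}(L),\quad\int_Lu_\infty\varphi^2=0,\quad e^{\delta t}u_0\in C^{2,\alpha}(S).
\]
For $h\in\R\theta_0\oplus\cU$, the tensor $z(h)$ is independent of $t$ up to an error in $e^{-\delta t}C^{0,\alpha}$. This property is preserved under products, and under composition with $\mathbf N$ and its derivatives. Thus $\cN$ is a smooth map from a neighbourhood of $0$ in $\R\theta_0\oplus\cU$ to $\cF$.

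\section{Spiralling Barriers}\label{sec:barriers}

\subsection{The Linearised Operator}

Slow decay enters through the sign of $\kappa$, which gives the following supersolution.

\begin{lem}\label{lem:zeta}
There are a smooth function $\zeta$ on $S$ and constants $c,C>0$ such that
\[
C^{-1}e^{-\delta t}\le\zeta\le Ce^{-\delta t},\qquad |z(\zeta)|\le C\zeta,\qquad \cL\zeta\le-c\,\zeta .
\]
\end{lem}

\begin{proof}
By \eqref{eq:asymp}, $\cL e^{-\delta t}=(\delta^2-\kappa\delta+o(1))e^{-\delta t}$ as $t\to\infty$. Since $\delta<\kappa$, there are $T_1>T_0$ and $c'>0$ with $\cL e^{-\delta t}\le-c'e^{-\delta t}$ for $t\ge T_1$. Let $\Phi$ be smooth, concave and non-decreasing, with $\Phi(x)=x$ for $x\le e^{-\delta(T_1+1)}$, and with $\Phi$ constant for $x\ge e^{-\delta T_1}$. Then $\zeta_0=\Phi(e^{-\delta t})$ satisfies $\cL\zeta_0\le0$ on $S$, and $\cL\zeta_0\le-c'\zeta_0$ for $t\ge T_1+1$.

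Solving a Dirichlet problem on a larger compact domain and cutting off, we find $\zeta_1\in C_c^\infty(S)$ with $\cL\zeta_1=-1$ on $\{t\le T_1+1\}$. We take $\zeta=\zeta_0+s\zeta_1$ with $s>0$ small.
\end{proof}

\begin{proposition}\label{prop:iso}
The operator $\cL\colon\cU\to\cF$ is an isomorphism. The coefficient of $t$ in $\cL^{-1}f$ is $\langle f\rangle/\kappa$. In particular, $\cL^{-1}f$ is bounded in $C^{2,\alpha}(S)$ when $\langle f\rangle=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:asymp}, the limit of $\cL u$ is $\kappa\beta+\varphi^{-2}\dv_L(\varphi^2\nabla u_\infty)$. As $L$ is closed and connected, there is a unique pair $(\beta,u_\infty)$ for which this equals a given $f_\infty$, and $\beta=\langle f\rangle/\kappa$.

It remains to solve $\cL u_0=f_0$ with $f_0\in e^{-\delta t}C^{0,\alpha}$. We solve on $\{t\le T\}$ with zero boundary values. By Lemma \ref{lem:zeta} and the maximum principle, the solutions are bounded by a fixed multiple of $\zeta$. Letting $T\to\infty$ and applying Schauder estimates gives $u_0\in e^{-\delta t}C^{2,\alpha}$. This solution is unique, since a solution of $\cL u_0=0$ which tends to zero at infinity vanishes.
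\end{proof}

\subsection{Spirals of Constant Pitch}

The function $\cL\theta_0\in\cF$ has limit $\varphi^{-2}\dv_L(\varphi^2\eta_0)$, so $\langle\cL\theta_0\rangle=0$. Define
\[
\theta=\theta_0-\cL^{-1}(\cL\theta_0).
\]
Then $\cL\theta=0$, $\theta\circ\tau=\theta+1$, and $\theta-\theta_0$ is bounded. Moreover $d\theta$ converges, at rate $e^{-\delta t}$ in $C^{1,\alpha}$, to a form $\eta$ on $L$ which is cohomologous to $\eta_0$. Since $\eta_0$ is not exact,
\[
e_0:=\langle|\nabla\theta|^2\rangle>0 .
\]

\begin{proposition}\label{prop:spirals}
For small $|\eps|$ there are solutions $u_\eps=\eps\theta+v_\eps$ of \eqref{eq:N}, with $v_\eps\in\cU$ and $\|v_\eps\|_{\cU}\le C\eps^2$. In particular $u_0=0$, and
\begin{equation}\label{eq:spirals}
u_\eps\circ\tau=u_\eps+\eps,\qquad \|z(u_\eps)-\eps z(\theta)\|_{C^{0,\alpha}}\le C\eps^2,\qquad |u_\eps-\eps\theta|\le C\eps^2(1+t).
\end{equation}
\end{proposition}

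\begin{proof}
The smooth map $(\eps,v)\mapsto\cN(\eps\theta+v)$, from a neighbourhood of the origin in $\R\times\cU$ to $\cF$, vanishes at the origin. There its derivative in $v$ is the isomorphism $\cL$, and its derivative in $\eps$ is $\cL\theta=0$. The implicit function theorem gives the result.
\end{proof}

\subsection{Joining Two Spirals}

The quadratic term $q(\theta)$ need not have a sign on $S$, but it does have one at infinity. Indeed, $V\theta$, its gradient and $V|\nabla\theta|^2$ all tend to zero, while $V\log b\to\gamma-1$. So by \eqref{eq:Lq} the limit of $q(\theta)$ is $(1-\gamma)|\eta|^2$. We set
\[
k_*=1-\gamma\ge1 .
\]
For $k>0$ we then have $\langle k|\nabla\theta|^2-q(\theta)\rangle=(k-k_*)e_0$. By Proposition \ref{prop:iso} there is a function $\chi_k$, bounded in $C^{2,\alpha}(S)$, such that
\begin{equation}\label{eq:corrector}
\cL\chi_k+k|\nabla\theta|^2-q(\theta)=(k-k_*)e_0\qquad\text{on all of }S .
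\end{equation}
Adding a constant, we arrange that $\chi_k\ge0$ if $k<k_*$, and $\chi_k\le0$ if $k>k_*$.

\bigskip

Let $\eps>0$ be small, and let $\eps'$ be either $0$ or $-\eps$. We write
\[
\lambda=\eps-\eps',\qquad D=u_\eps-u_{\eps'},\qquad \sigma=\frac{e^{kD}}{1+e^{kD}},\qquad P=\sigma(1-\sigma),
\]
and define
\begin{equation}\label{eq:hk}
h_k=\frac1k\log\big(e^{ku_\eps}+e^{ku_{\eps'}}\big)+\lambda^2P\chi_k .
\end{equation}

\begin{lem}\label{lem:barrier}
For fixed $k>0$ and small $\eps$, we have $\|z(h_k)\|_{C^{0,\alpha}}\le C\eps$, and
\[
\big|\cN(h_k)-\lambda^2P\,(k-k_*)e_0\big|\le C\eps^3P\qquad\text{on }\tilde S .
\]
The constant $C$ depends on $k$, but not on $\eps$.
\end{lem}

\begin{proof}
All error terms below are uniform on $\tilde S$. For $s\in[0,1]$ let $z_s=s\,z(u_\eps)+(1-s)z(u_{\eps'})$. By \eqref{eq:spirals}, $z_s=O(\eps)$ and $z(D)=\lambda z(\theta)+O(\eps^2)$.

The first term of \eqref{eq:hk} has gradient $\sigma\nabla u_\eps+(1-\sigma)\nabla u_{\eps'}$, and Hessian
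\[
\sigma\nabla^2u_\eps+(1-\sigma)\nabla^2u_{\eps'}+kP\,dD\otimes dD .
\]
Also $dP=kP(1-2\sigma)\,dD$, so that $z(P)=O(\eps P)$. These formulae give the bound on $\|z(h_k)\|_{C^{0,\alpha}}$, and show that
\begin{equation}\label{eq:jet}
z(h_k)=z_\sigma+\lambda^2P\,\big(\nabla\chi_k,\ \nabla^2\chi_k+k\,d\theta\otimes d\theta\big)+O(\eps^3P).
\end{equation}

Fix a point $y$, and consider $f(s)=\mathbf N(y,z_s)$. As $u_\eps$ and $u_{\eps'}$ are exact solutions, $f(0)=f(1)=0$. Moreover
\[
f''(s)=2q(D)+O(\eps^3)=2\lambda^2q(\theta)+O(\eps^3).
\]
For some $s\in(0,1)$ we have $f(\sigma)=-\frac12\sigma(1-\sigma)f''(s)$, and hence
\[
\mathbf N(y,z_\sigma)=-\lambda^2P\,q(\theta)+O(\eps^3P).
\]
On the segment from $z_\sigma$ to $z(h_k)$, the $z$-derivative of $\mathbf N$ differs by $O(\eps)$ from its value at $z=0$, which is $\cL$. Therefore \eqref{eq:jet} gives
\[
\cN(h_k)=\lambda^2P\big(-q(\theta)+\cL\chi_k+k|\nabla\theta|^2\big)+O(\eps^3P),
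\]
and we conclude by \eqref{eq:corrector}.
\end{proof}

\begin{proposition}\label{prop:barriers}
Fix $s\in(0,1/2]$, and let $\hup=h_{k_*-s}$ and $\hlo=h_{k_*+s}$. For all sufficiently small $\eps>0$,
\begin{equation}\label{eq:ordered}
\cN(\hup)\le0\le\cN(\hlo),\qquad 0\le\hup-\hlo\le16s+C\eps^2,
\end{equation}
where $C$ depends on $s$. Both barriers differ from $\max(u_\eps,u_{\eps'})$ by a bounded function. If $\eps'=0$, then in addition
\begin{equation}\label{eq:monotone}
\hlo>0,\qquad \hup\le Ce^{(k_*-s)u_\eps},\qquad 0\le\hup\circ\tau-\hup\le C\eps .
\end{equation}
\end{proposition}

\begin{proof}
The differential inequalities follow from Lemma \ref{lem:barrier}, since $e_0>0$ and $\lambda\ge\eps$. The first term of \eqref{eq:hk} equals
\[
\max(u_\eps,u_{\eps'})+k^{-1}\log\big(1+e^{-k|D|}\big).
\]
Its derivative in $k$ lies in $[-2k^{-2},0]$, and $k\geq1/2$ on the interval $[k_*-s,k_*+s]$. Together with the signs chosen for $\chi_k$, this proves \eqref{eq:ordered} and the statement which follows it.

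Now let $\eps'=0$, so that $h_k=-k^{-1}\log(1-\sigma)+\eps^2P\chi_k$. Since $-\log(1-\sigma)\ge\sigma\ge P$, we have $\hlo>0$ for small $\eps$. The upper bound for $\hup$ holds because $\log(1+e^{ku_\eps})$ and $P$ are both at most $e^{ku_\eps}$.

Finally, regard $h_k$ as a function of $u_\eps$ and of the point $\pi(y)\in S$. Its derivative with respect to $u_\eps$ is $\sigma+\eps^2kP(1-2\sigma)\chi_k$, which is positive and bounded for small $\eps$. The last inequality in \eqref{eq:monotone} now follows from $u_\eps\circ\tau=u_\eps+\eps$.
\end{proof}

\section{Solving Between the Barriers}\label{sec:solve}

For $T\ge T_0+1$ let $\tilde S_T=\{t\le T\}\subset\tilde S$. This domain is $\tau$-invariant, and its geometry up to the boundary is bounded independently of $T$. Let $C^{2,\alpha}_0(\tilde S_T)$ consist of the functions of finite $C^{2,\alpha}$ norm which vanish on $\partial\tilde S_T$.

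\begin{lem}\label{lem:comparison}
There is a $\rho_0>0$, independent of $T$, with the following properties. Let $h_1,h_2$ be functions on $\tilde S_T$ with $\|z(h_i)\|_{C^{0,\alpha}}\le2\rho_0$.
\begin{enumerate}
\item If $h_1-h_2$ is bounded, $\cN(h_1)\ge\cN(h_2)$, and $h_1\le h_2$ on $\partial\tilde S_T$, then $h_1\le h_2$.
\item The linearisation of $\cN$ at $h_1$ is an isomorphism from $C^{2,\alpha}_0(\tilde S_T)$ to $C^{0,\alpha}(\tilde S_T)$.
\end{enumerate}
\end{lem}

\begin{proof}
We can write $\cN(h_1)-\cN(h_2)=\cL'(h_1-h_2)$, where $\cL'$ is obtained by integrating the $z$-derivative of $\mathbf N$ along a segment. When $h_1=h_2$, this is the linearisation at $h_1$. The operator $\cL'$ has no zeroth order term, and its coefficients are within $C\rho_0$ of those of $\cL$. By Lemma \ref{lem:zeta}, if $\rho_0$ is small then $\cL'$ is uniformly elliptic and $\cL'\zeta\le-\frac c2\zeta$.

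On $\tilde S_T$, the function $\zeta$ has a positive lower bound, and $(1+\theta^2)^{1/2}$ is proper with bounded first and second derivatives. So for small $s_1>0$, the function $Z=\zeta+s_1(1+\theta^2)^{1/2}$ is positive and proper, and $\cL'Z<0$.

Suppose that $f$ is bounded, $\cL'f\ge0$, and $f\le0$ on the boundary. For any $s_2>0$, the function $f-s_2Z$ is negative on the boundary and at infinity, and it has no interior maximum. Thus $f\le s_2Z$, and letting $s_2\to0$ gives $f\le0$. This proves the first point, and injectivity in the second.

For surjectivity, we solve with zero boundary values on compact smooth domains which exhaust $\tilde S_T$. Multiples of $\zeta$ bound the solutions, and Schauder estimates allow us to pass to a limit.
\end{proof}

\begin{proposition}\label{prop:solve}
We may choose $s$, and then any sufficiently small $\eps>0$, so that for $\eps'\in\{0,-\eps\}$ there is a smooth solution $h$ of \eqref{eq:N} on $\tilde S$ with
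\[
\hlo\le h\le\hup,\qquad |z(h)|\le1/8 .
\]
When $\eps'=0$, the solution also satisfies $h\circ\tau>h$.
\end{proposition}

\begin{proof}
There are constants $C_1,C_2$, independent of $T$, $s$ and $\eps$, such that
\begin{align}
\|f\|_{C^{2,\alpha}}&\le C_1\big(\|\cL f\|_{C^{0,\alpha}}+\|f\|_{C^0}\big),\label{eq:schauder}\\
\|\cN(\hup+f)-\cN(\hup)-\cL f\|_{C^{0,\alpha}}&\le C_2\big(\|z(\hup)\|_{C^{0,\alpha}}+\|f\|_{C^{2,\alpha}}\big)\|f\|_{C^{2,\alpha}},\label{eq:remainder}
\end{align}
for $f\in C^{2,\alpha}_0(\tilde S_T)$. In \eqref{eq:remainder} we assume that $\|z(\hup)\|_{C^{0,\alpha}}$ and $\|f\|_{C^{2,\alpha}}$ are at most $1/16$. We normalise the norms so that $\|z(f)\|_{C^{0,\alpha}}\le\|f\|_{C^{2,\alpha}}$.

Fix $\rho\le\min(\rho_0,1/16)$ with $4C_1C_2\rho\le1$. Next fix $s\in(0,1/2]$ with $32C_1s\le\rho/4$. We take $\eps$ so small that Proposition \ref{prop:barriers} applies, and that $z(\hup)$ and $z(\hlo)$ have $C^{0,\alpha}$ norm at most $\rho$. For $p\in[0,1]$ consider the problem
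\begin{equation}\label{eq:path}
\cN(\hup+f)=(1-p)\,\cN(\hup),\qquad f\in C^{2,\alpha}_0(\tilde S_T),\qquad \|f\|_{C^{2,\alpha}}\le\rho .
\end{equation}

\begin{claim}\label{claim:apriori}
If $\eps$ is small, independently of $T$ and $p$, then every solution of \eqref{eq:path} satisfies $\hlo\le\hup+f\le\hup$ and $\|f\|_{C^{2,\alpha}}\le\rho/2$.
\end{claim}

To see this, note that $\cN(\hup)\le\cN(\hup+f)\le0\le\cN(\hlo)$. Lemma \ref{lem:comparison} then gives the ordering, and so $\|f\|_{C^0}\le16s+C\eps^2$ by \eqref{eq:ordered}. Since $\|\cN(\hup)\|_{C^{0,\alpha}}\le C\eps$, the estimates \eqref{eq:schauder} and \eqref{eq:remainder} give
\[
\|f\|_{C^{2,\alpha}}\le C_1(16s+C\eps)+\tfrac12\|f\|_{C^{2,\alpha}} .
\]
The claim follows from our choice of $s$.

\bigskip

The set of $p$ for which \eqref{eq:path} is solvable contains $0$. It is open by Claim \ref{claim:apriori}, Lemma \ref{lem:comparison} and the implicit function theorem, and it is closed by the Arzel\`a--Ascoli theorem. Taking $p=1$, we obtain a solution $h^T=\hup+f$ of \eqref{eq:N} on $\tilde S_T$. Along a sequence $T\to\infty$, these converge in $C^2_{\mathrm{loc}}$ to a solution $h$ with $\hlo\le h\le\hup$ and $|z(h)|\le2\rho\le1/8$. By elliptic regularity $h$ is smooth.

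Suppose that $\eps'=0$. The function $h^T\circ\tau$ also solves \eqref{eq:N} on $\tilde S_T$. By \eqref{eq:monotone}, $h^T\circ\tau-h^T$ is bounded, and is non-negative on the boundary. Lemma \ref{lem:comparison} gives $h^T\circ\tau\ge h^T$, and therefore $h\circ\tau\ge h$. As $\tilde S$ is connected, the strong maximum principle shows that either the inequality is strict everywhere, or $h$ is $\tau$-invariant. The latter is impossible, because $h\circ\tau^j\ge u_\eps+j\eps-C\to\infty$ as $j\to\infty$.
\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

Let $h$ be given by Proposition \ref{prop:solve}, and let $X=X_h$. By Section \ref{sec:radial}, $X$ is a two-sided, stable minimal immersion. Since $|\nabla h|\le1/8$, equation \eqref{eq:dX} shows that the induced metric $g_X$ satisfies
\begin{equation}\label{eq:metric}
\tfrac14|X|^2\,\bar g\le g_X\le4|X|^2\,\bar g .
\end{equation}
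We have $|\nabla y|+|\nabla^2y|\le C|y|$ by \eqref{eq:expansion}, and $z(h)$ is bounded. Hence $|\nabla^2X|\le C|X|$, and with \eqref{eq:metric} this gives $|A|\le C|X|^{-1}$. In both cases below we shall see that $\inf|X|>0$. Completeness of $g_X$ then follows from \eqref{eq:metric} and the completeness of $\bar g$.

\bigskip

We define $X_1$ by taking $\eps'=0$. Then $h\geq\hlo>0$, and so $|X_1|>|y|\ge1$. By Propositions \ref{prop:barriers} and \ref{prop:solve}, the sequence $h\circ\tau^j$ is strictly increasing in $j$, and locally uniformly on $\tilde S$,
\begin{equation}\label{eq:limits}
\lim_{j\to-\infty}h\circ\tau^j=0,\qquad\lim_{j\to+\infty}h\circ\tau^j=+\infty .
\end{equation}
The map $(y,s)\mapsto e^sy$ is a diffeomorphism from $S\times\R$ onto the open cone over $\Omega$. In these coordinates $X_1=(\pi,h)$.

Let $U\subset S$ be a small ball, and let $\tilde U$ be one of its lifts. Over $U$, the image of $X_1$ is the union of the graphs of the functions $h\circ\tau^j|_{\tilde U}$, $j\in\mathbb Z$. These graphs are strictly ordered, and by \eqref{eq:limits} they are locally finite in $U\times(0,\infty)$. Thus $X_1$ is an embedding with closed image in $S\times(0,\infty)$, and the graphs accumulate at every point of $U\times\{0\}$.

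If $X_1(y_i)$ is a bounded sequence in $\R^{n+1}$, then $\pi(y_i)$ stays in a compact subset of $S$, because $h>0$ and $S$ is proper. So there are no other accumulation points, and the closure of the image is $X_1(\tilde S)\cup S$. This proves the first point of the theorem.

\bigskip

We define $X_2$ by taking $\eps'=-\eps$. Now $h-\max(u_\eps,u_{-\eps})$ is bounded, as are $\theta-\theta_0$ and $\log|y|-t$. By \eqref{eq:spirals}, for small $\eps$,
\begin{equation}\label{eq:proper}
\eps|\theta_0|+\tfrac12t-C\le\log|X_2|\le\eps|\theta_0|+2t+C .
\end{equation}
The function $|\theta_0|+t$ is proper on $\tilde S$. Hence $X_2$ is proper, and $\inf|X_2|>0$.

To estimate the area, consider the fundamental domains $F_j=\{j\le\theta_0<j+1\}$. Each consists of a part in $\{t\le T_0\}$, whose $\bar g$-volume does not depend on $j$, together with a family of $t$-lines parametrised by a fundamental domain for the induced cover of $L$. Along each such line $\frac12\le\partial_t\log|X_2|\le2$, by the choice of $T_0$ and the bound on $\nabla h$. By \eqref{eq:metric}, the area element is comparable to $|X_2|^n\,d\mu_{\bar g}$. Integrating along the lines, we obtain
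\[
\mathrm{Area}\,\big(F_j\cap\{|X_2|<R\}\big)\le CR^n .
\]
By \eqref{eq:proper}, for large $R$ this set is empty unless $|j|\le C\log R$. This gives the upper bound.

Conversely, suppose that $\eps|j|\le\frac12\log R$ with $R$ large. By \eqref{eq:proper}, each $t$-line in $F_j$ starts in $\{|X_2|\le C\sqrt R\}$. It therefore spends a $t$-interval of length at least $\frac12$ in $\{R/e\le|X_2|<R\}$. Each such $F_j$ contributes at least $C^{-1}R^n$ to the area, and summing over $j$ gives the lower bound. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Slow Decay of the Leaves}\label{sec:slow}

We now give a sufficient condition for the hypotheses of Theorem \ref{thm:main}. The argument is a barrier version of Lawlor's curvature criterion \cite{La}. Following Cui \cite{Cu} and Zhang \cite{Zh}, we control the width of a tubular neighbourhood of the link by Howard's rolling theorem \cite{How}. That theorem implies that, in a compact manifold with positive Ricci curvature and minimal boundary, the normal exponential map of the boundary is a diffeomorphism onto its image up to the first focal distance.

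\begin{proposition}\label{prop:slow}
Let $\mathbf C\subset\R^{n+1}$, $n\ge3$, be a regular area-minimizing hypercone whose link satisfies
\[
B:=n-1+\sup_L|A_L|^2\le\frac{n^2}{400}.
\]
Then $\mathbf C$ is strictly stable, and both of its Hardt--Simon leaves have slow decay.
\end{proposition}

\begin{proof}
We have $\mu\le\sup|A_L|^2\le n^2/400<(n-2)^2/4$, so $\mathbf C$ is strictly stable.

Let $\Omega$ be a component of $\Sph^n\setminus L$, and let $s$ be the distance to $L$ in $\Omega$. Set $s_0=1/(4\sqrt B)$. The focal distance of $L$ is at least $\arctan(1/\sqrt B)\ge2s_0$. By the rolling theorem, $s$ is smooth on $\{0<s<2s_0\}$. Let $\kappa_i$ be the principal curvatures of $L$ with respect to the normal pointing into $\Omega$. For $s\le s_0$ we have $\tan s\le2s$ and $|\kappa_i|\tan s\le1/2$. Since $\sum\kappa_i=0$,
\begin{equation}\label{eq:laplacian}
\Delta s=-\sum_i\frac{\kappa_i+\tan s}{1-\kappa_i\tan s}=-\tan s\sum_i\frac{1+\kappa_i^2}{1-\kappa_i\tan s}\ge-4Bs .
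\end{equation}

For a function $f$ on $\Omega$, the hypersurface $\{e^{f(\omega)}\omega\colon\omega\in\Omega\}$ has area element $e^{nf}W$, where $W=(1+|\nabla f|^2)^{1/2}$. It is minimal if and only if
\[
\mathcal M(f):=\dv_{\Sph^n}\Big(\frac{\nabla f}{W}\Big)-\frac nW=0 .
\]
Choose a smooth function $\xi\colon(0,\infty)\to[0,1]$ with $\xi=1$ on $(0,s_0/2]$, $\xi=0$ on $[s_0,\infty)$, and $|\xi'|\le4/s_0$. Let $G$ be a primitive of $2\xi(s)/(ns)$. Then $f_0=-G(s)$ is smooth on $\Omega$.

\begin{claim}
$\mathcal M(f_0)<0$ on $\Omega$.
\end{claim}

This is clear where $s\geq s_0$, since $\mathcal M(f_0)=-n$ there. For $s\le s_0$,
\[
-W\mathcal M(f_0)=n+\frac{G''}{1+(G')^2}+G'\Delta s ,
\]
and $G'\Delta s\ge-8B/n$ by \eqref{eq:laplacian}. If $s\le s_0/2$, then $G''=-\frac n2(G')^2$, so the right-hand side is at least $n/2-8B/n>0$. If $s_0/2\le s\le s_0$, then $G''\ge-24/(ns_0^2)=-384B/n$, so the right-hand side is at least $n-392B/n>0$. This proves the claim.

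\bigskip

The leaf over $\Omega$ is given by a function $f_S$ with $\mathcal M(f_S)=0$. Suppose that \eqref{eq:expansion} holds with $\gamma=\gamma_-$. On the end of the leaf $\tan s=v/r$ is comparable to $r^{\gamma_--1}$. So as $s\to0$,
\[
f_S=\frac{|\log s|}{1-\gamma_-}+O(1),\qquad f_0=\frac{2|\log s|}{n}+O(1).
\]
Since $1-\gamma_->n/2$, the difference $f_S-f_0$ tends to $-\infty$ at $\partial\Omega$, and it attains a maximum in $\Omega$. At that point the two gradients agree and $\nabla^2f_S\le\nabla^2f_0$. Thus $0=\mathcal M(f_S)\le\mathcal M(f_0)<0$, which is a contradiction.
\end{proof}

\section{Cones with Links of High Genus}

In this section we deduce Corollary \ref{cor:main}. Let $H=\{(x_0,x)\in\Sph^3\subset\R\times\R^3\colon x_0>0\}$ be an open hemisphere. For $E\subset H$ and $d\ge2$, write
\[
E^{(d)}=\{(x_0p,x)\colon(x_0,x)\in E,\ p\in\Sph^d\}\subset\Sph^{d+3}.
\]
This set is homeomorphic to $E\times\Sph^d$.

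\begin{proposition}[Zhang {\cite[Theorem 1.3 and Section 4]{Zh}}]\label{prop:zhang}
For every sufficiently large odd integer $m$ there are constants $C_m$ and $d_0(m)$ with the following property. For each $d\ge d_0(m)$ there is a closed, connected, embedded surface $\Gamma\subset H$ of genus $m$ such that $L=\Gamma^{(d)}$ is minimal in $\Sph^{d+3}$, the cone over $L$ is area-minimizing, and $\sup_L|A_L|^2\le C_md$.
\end{proposition}

Fix one such $m\ge3$, and let $n=d+3$. For all large $n$ we have $n-1+C_md\le n^2/400$. By Proposition \ref{prop:slow}, the cone over $L$ is then strictly stable, and its leaves have slow decay.

\bigskip

The surface $\Gamma$ bounds a compact connected region $K\subset H\cong\R^3$, and $\Omega=(\operatorname{int}K)^{(d)}$ is a component of $\Sph^n\setminus L$. The leaf $S$ over $\Omega$ is therefore homotopy equivalent to $K\times\Sph^d$. As $K$ is a compact $3$-manifold with boundary $\Gamma$, its Euler characteristic is
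\[
\chi(K)=\tfrac12\chi(\Gamma)=1-m ,
\]
and $b_3(K)=0$. Hence $b_1(K)=m+b_2(K)>0$, and $K$ has a connected infinite cyclic cover $\tilde K$. Let $\tilde S\simeq\tilde K\times\Sph^d$ be the corresponding cover of $S$.

\bigskip

We compute the homology of $\tilde K$ as in Milnor \cite{Mi}. A triangulation of $K$ makes the rational chain complex of $\tilde K$ a finite complex of finitely generated free modules over the principal ideal domain $\Lambda=\mathbb Q[\tau,\tau^{-1}]$. If $r_i$ is the rank of $H_i(\tilde K;\mathbb Q)$ over $\Lambda$, then
\[
r_0-r_1+r_2-r_3=\chi(K)=1-m .
\]
Here $r_0=0$ since $H_0(\tilde K;\mathbb Q)=\mathbb Q$, and $r_3=0$ since $\tilde K$ is a connected $3$-manifold with non-empty boundary. Thus $r_1\ge m-1>0$, and $H_1(\tilde K;\mathbb Q)$ contains a copy of $\Lambda$. It follows that
\[
b_1(\tilde S)=b_1(\tilde K)=\infty .
\]
We apply Theorem \ref{thm:main} to this cover, and let $M_1$ and $M_2$ be the hypersurfaces given by $X_1$ and $X_2$. Their second fundamental forms are bounded, because $|A|\le C|X_i|^{-1}$ and $\inf|X_i|>0$. The interior of a compact manifold with boundary has finite Betti numbers, so neither hypersurface has finite topological type. This proves Corollary \ref{cor:main}. \qed

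\begin{rem}
By \cite{CSZ}, both $M_1$ and $M_2$ have exactly one end, and by \cite{LW} their spaces of $L^2$ harmonic $1$-forms are finite dimensional. Corollary \ref{cor:main} shows that the finiteness theorem of \cite{LW} does not extend from $L^2$ cohomology to ordinary cohomology.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AM} S.~Aryan and A.~D.~McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

\bibitem{CSZ} H.-D.~Cao, Y.~Shen and S.~Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. \textbf{4} (1997), 637--644.

\bibitem{CG} O.~Chodosh and M.~Gianocca, \emph{Minimal hypersurfaces of Morse index one}, arXiv:2607.27444.

\bibitem{CL} O.~Chodosh and C.~Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. \textbf{233} (2024), 1--31.

\bibitem{CLMS} O.~Chodosh, C.~Li, P.~Minter and D.~Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

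\bibitem{Co} J.~D.~Cole, \emph{On a quasi-linear parabolic equation occurring in aerodynamics}, Quart. Appl. Math. \textbf{9} (1951), 225--236.

\bibitem{Cu} H.~Cui, \emph{Lawlor's curvature criterion and topologically trivial area-minimizing hypercones of Hsiang type}, arXiv:2610.31341.

\bibitem{Ed} N.~Edelen, \emph{Degeneration of 7-dimensional minimal hypersurfaces which are stable or have a bounded index}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem{FC} D.~Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three manifolds}, Invent. Math. \textbf{82} (1985), 121--132.

\bibitem{FS} D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

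\bibitem{Gu} R.~Gulliver, \emph{Index and total curvature of complete minimal surfaces}, Proc. Sympos. Pure Math. \textbf{44} (1986), 207--211.

\bibitem{HS} R.~Hardt and L.~Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem{HLW} H.~Hong, H.~Li and G.~Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{Ho} E.~Hopf, \emph{The partial differential equation $u_t+uu_x=\mu u_{xx}$}, Comm. Pure Appl. Math. \textbf{3} (1950), 201--230.

\bibitem{How} R.~Howard, \emph{Blaschke's rolling theorem for manifolds with boundary}, Manuscripta Math. \textbf{99} (1999), 471--483.

\bibitem{KM} N.~Kapouleas and P.~McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. \textbf{11} (2023), 299--439.

\bibitem{La} G.~R.~Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. \textbf{91} (1991), no.~446.

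\bibitem{LW} P.~Li and J.~Wang, \emph{Minimal hypersurfaces with finite index}, Math. Res. Lett. \textbf{9} (2002), 95--103.

\bibitem{Ma} L.~Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem{Mi} J.~Milnor, \emph{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, 115--133.

\bibitem{Ty} J.~Tysk, \emph{Finiteness of index and total scalar curvature for minimal hypersurfaces}, Proc. Amer. Math. Soc. \textbf{105} (1989), 429--435.

\bibitem{Zh} Y.~Zhang, \emph{A generalized Lai--Wei construction and new families of area-minimizing hypercones}, arXiv:2611.05149.

\end{thebibliography}

\end{document}
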